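\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\def\ZZ{{\mathbb Z}}\def\RR{{\mathbb R}}\def\BB{{\mathbb B}}
\def\cE{{\mathcal E}}\def\cT{{\mathcal T}}\def\cU{{\mathcal U}}\def\cV{{\mathcal V}}
\def\cP{{\mathcal P}}\def\cZ{{\mathcal Z}}\def\fw{{\mathfrak w}}
\def\ex{{\rm ex}}\def\id{{\rm id}}
\def\sm{{\mathsf m}}\def\sn{{\mathsf n}}\def\so{{\mathsf o}}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{coro}[lemm]{Corollary}

\title[Robustly exposed saddles]{Robustly exposed saddles and phase transitions near step skew-products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a step skew-product over a horseshoe such that every $C^r$-close diffeomorphism has a homoclinic class $H(P)$ containing a saddle $Q$ whose stable manifold is disjoint from the unstable manifold of $P$. The central Lyapunov spectrum of this class has a gap, and its pressure function has a first order phase transition. It follows that the heteroclinic connecting lemma is false in the $C^r$ topology for large $r$, including $r=\infty$, and that homoclinic classes of $C^r$-generic diffeomorphisms can intersect without being equal. The examples exist on every closed manifold of dimension at least $24$.
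\end{abstract}

\maketitle

\section{Introduction}

The topological pressure of a continuous potential $\varphi$ on a compact invariant set is the supremum of $h_\mu+\int\varphi\,d\mu$ over the invariant probability measures $\mu$. The measures that attain it are the \emph{equilibrium states}. One speaks of a \emph{first order phase transition} when the pressure of $t\varphi$ is not differentiable in $t$. For H\"older potentials on a hyperbolic basic set this never happens. Beyond hyperbolicity the role of basic sets is played by the \emph{homoclinic classes}. The class $H(P)$ of a saddle $P$ is the closure of the transverse intersections of the invariant manifolds of its orbit, and it is always transitive.

Transitivity does not exclude phase transitions. A class may contain an \emph{exposed} piece, which the other orbits of the class approach but cannot imitate statistically. Such a piece opens a gap in the Lyapunov spectrum, and the gap forces a corner in the pressure. In the porcupine-like horseshoes of \cite{DHRS,LOR,DG} the exposed piece is a saddle. In the step skew-products of D\'iaz, Gelfert, and Rams \cite{DGR} it is a horseshoe, and the transition is \emph{rich}: both phases have positive entropy. Other examples of intersecting or incomplete homoclinic classes appear in \cite{DS,BCGP}.

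In all these examples the exceptional behavior comes from a coincidence that a small perturbation destroys. In the $C^1$ topology this is unavoidable. Hayashi's connecting lemma \cite{Hay,WX} says that if $W^u(P)$ accumulates on a point of $W^s(Q)$ outside the orbit of $Q$, then a $C^1$-small perturbation makes the two manifolds meet. As a consequence, for $C^1$-generic diffeomorphisms homoclinic classes are disjoint or equal \cite{CMP}, they are chain recurrence classes \cite{BC}, and the Lyapunov vectors of their periodic orbits have convex closure \cite{ABCDW}. See \cite{DGWY} for recent refinements. On such grounds it was suggested in \cite{DGR} that the configuration behind the gap is atypical.

Whether this is so for smooth systems depends on a smooth connecting lemma. Smooth perturbation lemmas are known in special situations, such as the sphere \cite{Pix} or a one-dimensional center \cite{GS}. The smooth closing lemma is known to fail on a noncompact surface \cite{Gut} and within the class of Hamiltonian flows \cite{Her}.

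In this paper we show that exposure can be robust. We construct a $C^\infty$ step skew-product with the following properties, which persist under all $C^r$-small perturbations, skew-products or not. There are saddles $P$ and $Q$ with $Q\in H(P)$, and $W^u(P)$ accumulates on $W^s(Q)$ without meeting it (Theorem~\ref{t.exposed}). The measure $\delta_Q$ is separated by a gap from all other ergodic measures of the class (Proposition~\ref{p.gap}), and the pressure has a first order phase transition (Theorem~\ref{t.phase}). Thus the connecting lemma and the three generic properties above all fail in high regularity.

Let us explain the mechanism. A perturbation moves $W^s(Q)$ by an unknown amount, so an orbit can approach it robustly only by measuring its position. Our fiber maps form a small analog computer that simulates a copy of itself at a smaller scale. The simulation detects the perturbation and cancels it to first order. The copy is therefore more accurate than the original, and it simulates a still better copy. The $n$th copy sends orbits that stay near $Q$ for $n$ iterates, observes where they come out, and corrects the aim of the next copy.

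Reliability through self-simulation is an idea of G\'acs \cite{Gac}; see also \cite{DRS}. Cancelling systematic errors to first order is the principle of dynamically corrected quantum gates \cite{KV}. We also use Bennett's device of undoing a computation \cite{Ben} and Luenberger's observers \cite{Lue}. Realizing prescribed maps as rescaled iterates goes back to Turaev \cite{Tur}. We use these works as sources of ideas only.

The result has two limitations. The dimension and $r$ are large, and we say nothing about $r=2$ or about dimension three. Also, our exposed piece is a saddle, so one phase has zero entropy and the transition is not rich.

In Section~\ref{s.2} we state the properties of the fiber maps (Proposition~\ref{p.machine}) and define the skew-product. Sections~\ref{s.3}, \ref{s.4}, and \ref{s.5} treat the homoclinic class, the gap, and the phase transition. The proof of Proposition~\ref{p.machine} is postponed to Sections~\ref{s.6}--\ref{s.9}.

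\section{A class of skew-products}\label{s.2}

A \emph{machine} is a finite family $(f_i)_{i\in I}$ of orientation preserving embeddings $f_i\colon D_i\to\RR^d$, called \emph{gates}, defined on pairwise disjoint closed boxes. We regard it as one partially defined map. The \emph{itinerary} of a point is the sequence of boxes that it visits.

\begin{prop}\label{p.machine}
For $d=22$ there are a $C^\infty$ machine, a $C^r$ neighborhood $\cV$ of it with $r<\infty$, a ball $\Delta$, a constant $C_0$, symbols $q,\ex\in I$, a substitution $\sigma$ on $I$, and a word $\fw_0$ with the following properties.
\begin{itemize}
\item[\bf(F0)] We have $\sigma(q)=q$. The word $\sigma(\ex)$ begins with $q\,\ex$, and $q$ occurs nowhere else in the words $\sigma(i)$, $i\ne q$. Each of these words has at least two symbols other than $q$. The word $\fw_0$ contains $\ex$ but not $q$.
\item[\bf(F1)] For every machine in $\cV$, every point of $\Delta$ has an infinite orbit with itinerary $\fw=\fw_0\,\sigma(\fw_0)\,\sigma^2(\fw_0)\ldots$. This orbit stays at distance at least $1/C_0$ from the boundaries of the boxes.
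\item[\bf(F2)] The tail $\sigma^n(\fw)$ of $\fw$ is a concatenation of words $\sigma^n(i)$, called \emph{blocks of level $n$}. Along the orbits in {\rm(F1)}, the logarithm of the Jacobian over such a block is at most $C_0(n+1)$.
\item[\bf(F3)] The gate $f_q$ is a homothety of ratio at least $2$ about an interior point of $D_q$.
\end{itemize}
\end{prop}

Take a ball $D_\ast$ disjoint from all $D_i$ and $f_i(D_i)$, and a large ball $\BB$ containing all these sets. Extend each $f_i$ to an embedding of $\BB$ into its interior that maps $D_\ast$ and the boxes $D_j$, $j\ne i$, into the interior of $D_\ast$. Add a symbol $0$ and an embedding $f_0$ that maps $D_\ast$ into the interior of $\Delta$ and all $D_j$ into the interior of $D_\ast$. We take all these new branches to be affine contractions with Jacobian in $(0,e^{-C_2-1})$. The constant $C_2$ depends only on $C_0$, $\sigma$, and $\fw_0$, and is fixed in Section~\ref{s.4}.

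Let $\Phi$ be a Smale horseshoe map of a disc into its interior, with rectangles $R_i\subset[0,1]^2$, $i\in I\cup\{0\}$. On $R_i$ it is affine, contracts the coordinate $s$, and expands the coordinate $t$. The other points of the square go to a trapping region disjoint from the square. We choose the expansion very strong, and then the contraction much stronger. Put
\[
F(s,t,z)=(\Phi(s,t),f_i(z))\qquad\text{for }(s,t)\in R_i,\ z\in\BB.
\]
The maps $f_i$ are isotopic, so $F$ extends to an embedding of a $24$-dimensional ball into its interior that fibers over $\Phi$. It therefore extends to a diffeomorphism of any closed manifold of dimension $24$. In higher dimensions we add coordinates with successively stronger contractions.

For $g$ close to $F$, the maximal invariant set $\Lambda$ in $[0,1]^2\times\BB$ has a partially hyperbolic splitting $E^{ss}\oplus E^c\oplus E^{uu}$ with $\dim E^c=d$. There are two fixed saddles, $P\in R_q\times D_\ast$ of $u$-index $1$ and $Q\in R_q\times D_q$ of $u$-index $d+1$.

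\section{Dynamical properties}\label{s.3}

We first show that an arbitrary perturbation of $F$ still contains a machine. We tacitly enlarge the square and the rectangles a little.

\begin{lemm}\label{l.reduce}
There are $r_0<\infty$ and a $C^{r_0}$ neighborhood $\cU$ of $F$ with the following property. For $g\in\cU$ there are a machine $(g_i)\in\cV$, hypersurfaces $\Sigma_i\subset R_i\times\BB$ transverse to the $t$-direction, and surjections $\Pi\colon\Sigma_i\to D_i$ that are $C^1$-close to $(s,t,z)\mapsto z$, such that
\[
\mathbf x\in\Sigma_i,\quad g_i(\Pi\mathbf x)\in D_j\quad\Longrightarrow\quad g(\mathbf x)\in\Sigma_j,\quad \Pi g(\mathbf x)=g_i(\Pi\mathbf x).
\]
\end{lemm}

\begin{proof}
We use the $C^r$ section theorem \cite{HPS}: if a graph transform contracts the fibers more strongly than the $j$th power of the Lipschitz constant of the base map, then its invariant section is $C^j$ and depends continuously on the data.

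Given a line field on $\bigcup R_i\times\BB$, extend it by a fixed cutoff to the $s$-direction and pull it back by $g$. The fixed point is an invariant line field that is $C^{r+1}$-close to the $s$-direction. Collapsing its integral curves turns $g$ into a map of $(t,z)$ that is $C^{r+1}$-close to the one given by $F$. Additional contracted coordinates are removed first in the same way, one at a time.

Next, given graphs $t=\Gamma_j(z)$ over neighborhoods of the boxes $D_j$, glue them by fixed cutoffs into one graph over $\BB$, and pull it back by the $i$th branch. The fixed point consists of graphs $\Gamma_i$ that are uniformly bounded in $C^r$. Let $\Sigma_i$ be the union of the collapsed curves over the graph of $\Gamma_i|_{D_i}$, and let $g_i(z)$ be the $z$-component of the image of $(\Gamma_i(z),z)$. For $F$ this component does not depend on $t$. Hence $g_i$ is $C^r$-close to $f_i$.
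\end{proof}

\begin{theo}[Robustly exposed saddle]\label{t.exposed}
If $\cU$ is small enough, then for every $g\in\cU$:
\begin{itemize}
\item[(1)] $Q\in H(P)$, the manifold $W^u(Q)$ meets $W^s(P)$ transversely, and $W^u(P)$ accumulates on a point of $W^s(Q)\setminus\{Q\}$;
\item[(2)] $W^s(Q)$ is disjoint from a neighborhood of $P$. In particular, $W^u(P)\cap W^s(Q)=\emptyset$ and $P\notin H(Q)$.
\end{itemize}
\end{theo}

\begin{proof}
Call a curve \emph{vertical} if it is tangent to a thin invariant cone about the $t$-direction and crosses the square. Its $z$-coordinate is almost constant. It is \emph{idle} if this coordinate lies in $D_\ast$. It is \emph{working in state $i$} if it meets $\Sigma_i$ at a point whose projection lies on one of the orbits in (F1). By the margin in (F1), its $z$-coordinate then lies in $D_i$.

The image of a vertical curve consists of one vertical curve for each symbol and of points that are trapped. An idle curve yields a working curve for the symbol $0$, and idle curves for the other symbols. By Lemma~\ref{l.reduce}, a curve working in state $i$ yields a working curve for the symbol $i$. It yields idle curves for the other symbols. Hence an orbit that starts on an idle curve and is not trapped alternates between stays in $D_\ast$ and prefixes of $\fw$, and it may end by staying in $D_\ast$ or by following $\fw$ forever. Since $\fw$ is not eventually equal to $q$, the orbit does not converge to $Q$. Idle curves cover a neighborhood of $P$, which proves (2).

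Every idle curve meets $W^s(P)$ transversely. The local manifold $W^u_{\rm loc}(P)$ is idle, so $W^u(P)$ contains a point $\mathbf x$ that follows $\fw$ forever. The curve through $g^n(\mathbf x)$ has idle curves in its image. So $\mathbf x$ is a limit of transverse homoclinic points, and $\mathbf x\in H(P)$. By (F0), $\sigma^n(\ex)$ begins with $q^n\,\ex$. The iterates of $\mathbf x$ just before these runs of $q$ accumulate on a point of $W^s(Q)\setminus\{Q\}$. Thus $Q\in H(P)$. Finally, the image of $W^{uu}_{\rm loc}(Q)$ contains idle curves.
\end{proof}

\begin{coro}
Let $M$ be a closed manifold of dimension at least $24$. For every sufficiently large $r$, including $r=\infty$, the heteroclinic connecting lemma fails in ${\rm Diff}^r(M)$. On a nonempty open subset of ${\rm Diff}^r(M)$, two distinct homoclinic classes intersect, and some homoclinic class is not a chain recurrence class.
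\end{coro}

\begin{proof}
The classes $H(P)$ and $H(Q)$ both contain $Q$, so they lie in the same chain recurrence class. But $P\notin H(Q)$.
\end{proof}

\section{Lyapunov exponents. Spectral gap}\label{s.4}

Put $\varphi=\log\lvert\det Dg|_{E^c}\rvert$. Then $\chi(\mu)=\int\varphi\,d\mu$ is the sum of the central Lyapunov exponents of $\mu$. By (F3), $\chi(\delta_Q)>2$.

\begin{prop}\label{p.gap}
If $\cU$ is small enough and $g\in\cU$, then every ergodic measure $\mu\ne\delta_Q$ on $H(P)$ satisfies $\chi(\mu)\le1$.
\end{prop}

\begin{proof}
Consider a subword of $\fw$ of length $\ell$ whose longest run of $q$ has length $\ell_q$. We claim that the logarithm of the Jacobian over it is at most
\begin{equation}\label{e.segment}
\ell/2+C_1(\ell_q+1).
\end{equation}
Fix $n$. Apart from a bounded number of symbols, the subword is made of blocks of level $n$. Those different from $q$ have length at least $2^n$, so together they contribute at most $C_0(n+1)2^{-n}\ell$. A block $q$ of level $n$ is the first symbol of a block $\sigma^j(\ex)$ with $j>n$. For each $j$ there are at most $2^{-j}\ell+1$ such symbols, and at most $2\ell_q$ values of $j$ occur. These blocks contribute at most $C_0(2^{-n}\ell+2\ell_q)$. Taking $n$ large gives \eqref{e.segment}.

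For a prefix of $\fw$ we have $\ell_q\le1+\log_2\ell$. So we can fix $C_2>0$ such that \eqref{e.segment} is at most $\ell+C_2-1$ for all prefixes.

Now take an orbit in $W^u(P)\cap\Lambda$. While it follows $\fw$, it stays on the same strong unstable curves as an orbit in $\bigcup\Sigma_i$. By Lemma~\ref{l.reduce} and bounded distortion, its Birkhoff sums of $\varphi$ differ from the logarithmic Jacobians of the machine by at most $1$, if $\cU$ is small. At all other times $\varphi\le-C_2$, and each prefix of $\fw$ is preceded by such a time. Hence the sum of $\varphi$ over any orbit segment of length $\ell$ is at most $\ell+C_1(\ell_q+1)+1$, where $\ell_q$ is now the longest stay of the segment in $R_q\times D_q$. This inequality passes to the closure, and so it holds on $H(P)$.

If $\mu\ne\delta_Q$ is ergodic, then $\mu(R_q\times D_q)<1$. By the ergodic theorem, $\ell_q=o(\ell)$ along typical orbits. Thus $\chi(\mu)\le1$.
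\end{proof}

In particular, the Lyapunov vectors of the periodic orbits of $H(P)$ do not have convex closure.

\section{Thermodynamical formalism}\label{s.5}

Let $\cP(t)$ be the pressure of $-t\varphi$ on $H(P)$.

\begin{theo}[Robust phase transition]\label{t.phase}
For every $g\in\cU$ there is $t_c<0$ such that $\cP(t)=-t\chi(\delta_Q)$ for $t\le t_c$ and
\[
D^-\cP(t_c)=-\chi(\delta_Q)<-1\le D^+\cP(t_c).
\]
For $t<t_c$ the only equilibrium state is $\delta_Q$. If $g$ is $C^\infty$, then at $t_c$ it coexists with an ergodic equilibrium state of positive entropy.
\end{theo}

\begin{proof}
Let $\cP_1(t)$ be the supremum of $h_\mu-t\chi(\mu)$ over the ergodic measures $\mu\neq\delta_Q$ on $H(P)$. Then $\cP(t)=\max\{\cP_1(t),-t\chi(\delta_Q)\}$. By Proposition~\ref{p.gap}, the convex function $\cP_1$ has slopes at least $-1$. Moreover, $\cP_1(0)>0$ because the class is nontrivial. So the two functions cross exactly once, at some $t_c<0$. This gives all assertions but the last.

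For $C^\infty$ maps the entropy is upper semicontinuous \cite{New}. A limit of measures that almost realize $\cP_1(t_c)$ is then an equilibrium state with $\chi\le1$. It has an ergodic component $\mu\ne\delta_Q$ that is an equilibrium state, and $h_\mu=t_c(\chi(\mu)-\chi(\delta_Q))>0$.
\end{proof}

\section{Construction of the machine}\label{s.6}

The rest of the paper proves Proposition~\ref{p.machine}.

\subsection{Constants}
Let $k=10$. We write points of $\RR^d$ as
\[
z=(x,w),\qquad x=(\xi,u)\in\RR^k\times\RR^k,\qquad w=(y,v)\in\RR^2.
\]
We use the maximum norm, and $e_1,\dots,e_k$ is the basis of the $\xi$-space. We choose, in this order, a large integer $a$, a large power of two $W$, a large power of two $N$, a large $r$, and a small $\theta>0$. Put
\[
h=N^{-1},\quad\lambda=N^{-2},\quad\kappa=N^{-11},\quad\delta=N^{-16},\quad\varrho=N^{1/3}.
\]
Unless stated otherwise, constants may depend on $a$ and $W$ but not on $N$. \emph{The exponent in a bound $N^{O(1)}$ is always independent of $a$ and $W$.} A quantity is \emph{negligible} if it is $O(N^{-j})$ for every $j$.

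\subsection{Gates}
A \emph{step} is a translation $t$ by a vector in $\{-h,0,h\}^d$ with nonzero $\xi$-part. The \emph{generators} are:
\begin{itemize}
\item the shears $z_i\leftarrow z_i\pm z_j$, where $z_i$ and $z_j$ are not both $\xi$-coordinates;
\item the scalings $z_i\leftarrow2^{\pm1}z_i$, where $z_i$ is not a $\xi$-coordinate;
\item the unit translations $z_i\leftarrow z_i\pm1$, and the exchange $J$ of $\xi$ and $u$;
\item the map $E\colon y\leftarrow e^{\gamma u_1}y$, with $\gamma=h$.
\end{itemize}
The shears and scalings generate the group $G$ of matrices in ${\rm GL}_d(\ZZ[\frac12])$ with positive determinant. The map $E^{-1}$ is the conjugate of $E$ by the sign change of $(u_1,u_2)$.

The machine lives on seven copies $X,X_{\rm b},X_S,X_{\bar S},X_B,X_\pi,X_q$ of $\RR^d$. At the end we place the relevant bounded parts of them disjointly in one $\RR^d$. A \emph{core letter} is a map $t\circ g\colon X\to X$, where $t$ is a step and $g$ is a generator or the identity. A \emph{peripheral letter} is a step in the $\xi$-directions, viewed as a map from $X$ to one of $X_S,X_{\bar S},X_B,X_\pi$. Number all letters as $G_1,\dots,G_T$.

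The \emph{table} is a polynomial map $p\colon\RR^k\to\RR^2$ of degree at most $N^2$, to be chosen below. We write $p(x)=p(\xi)$. The \emph{core gates} are
\[
\rho\colon\{|z|\le(2T+2)W\}\subset X\to X_{\rm b},\qquad\rho(x,w)=(x,p(x)-w),
\]
and the following maps $g_m$, $|m|\le T$, defined on the \emph{slabs} $\{|x|,|v|\le W,\ |y-mW|\le W/8\}$ of $X_{\rm b}$. For $1\le\tau\le T$,
\[
g_\tau(z)=z+\tau We_y,\quad g_{-\tau}(z)=G_\tau(z+\tau We_y),\quad g_0(z)=(u-ye_1,\xi,-w).
\]
The gates $g_\tau$ and $g_0$ take values in $X$.

An \emph{address} is a point of $h\ZZ^k$, and its \emph{cell} is the cube of radius $h/4$ about it. Let $z\in X$ and $|z|\le W/10$. If $p(\xi)$ is close to $\tau We_y$, the machine applies
\begin{equation}\label{e.fetch}
g_{-\tau}\circ\rho\circ g_\tau\circ\rho=G_\tau .
\end{equation}
The exact value of $p$ cancels here. An address used in this way is \emph{ordinary}. If instead $|p(\xi)|\le2$, the machine applies $\omega=g_0\circ\rho$. We regard $\omega$ as one more core letter, and write $\omega_0$ for the linear map to which it reduces when $p=0$. A \emph{call} is the composition
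\[
K=(\xi_1\leftarrow\xi_1-y)\circ\omega\circ J,\qquad K(x,w)=(x,w-p(Jx)).
\]
Its inverse is its conjugate by $w\mapsto-w$. The address reached after $\omega$ depends on $y$. So several calls can be made at the same $x$ and still have different continuations.

The \emph{peripheral gates} depend on $\theta$ and on a matrix $\Gamma$, initially the identity $I$. Let $\mathbf C=\{|z|\le W\}$ and $b=2he_k$. Let $\alpha_1,\alpha_2,\alpha_3$ be ordinary addresses of size $O(h)$, viewed as points with $u=w=0$. Put
\[
\begin{array}{ll}
S\colon\mathbf C\subset X_S\to X, & y\leftarrow\theta y,\\
\bar S\colon S(\mathbf C)\subset X_{\bar S}\to X, & y\leftarrow y/\theta,\\
B\colon\mathbf C\subset X_B\to X, & B(z)=\Gamma z+(\Gamma-I)\alpha_1/(\delta-1),\\
\pi\colon\mathbf C\subset X_\pi\to X_q, & \pi(z)=z,\\
q\colon\psi_q(\mathbf C)\subset X_q\to X_q, & q=\psi_q^{-1},\quad\psi_q(z)=B(\alpha_2+\delta z)-\alpha_2,\\
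\ex\colon\ex^{-1}(\mathbf C)\subset X_q\to X,\quad & \ex(z)=\alpha_3+(z-b)/\theta .
\end{array}
\]
All gates preserve orientation. For $\Gamma=I$ we have $q(z)=z/\delta$, which is (F3).

\subsection{Routines}
We write a point of $X$ as a \emph{reference point} plus small \emph{data}. The $\xi$-part of the reference point is the \emph{counter}. It moves through addresses with $|\xi|\le c_0$ and $\xi_k>0$, where $c_0$ is a small constant. As long as it does not repeat an address, we may prescribe the letter to be executed at each one. Each of the following \emph{operations} on the data takes $O(N)$ letters, during which the counter can follow any prescribed lattice path.
\begin{itemize}
\item A shear, a scaling, $E$, or $y\leftarrow\theta^{\pm1}y$. We apply it when the reference point has $u=w=0$. This does not move the counter, and further steps restore $u=w=0$.
\item The translation by $\pm he_y$. We count the $y$-part of a step as data.
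\item The map $w\leftarrow w\pm p(u)$. This is $K^{\mp1}$, with $\omega$ executed in the cell of the address $0$. We require $p$ to be negligible on this cell.
\end{itemize}
By conjugations and commutators, a shear with coefficient $2^{-j}$ or a translation by $2^{-j}h$ along an axis takes $O(j+1)$ operations. A \emph{routine} is a sequence of operations.

A \emph{wire} to a reference point $\zeta$ is defined as follows. Using $S$ once for each coordinate, replace the data $z$ by $\theta(z+\zeta-\alpha_3)$. Here each coordinate of $\zeta-\alpha_3$ is put into $y$ by steps just before $S$ is applied. Then enter $X_\pi$ at the reference point $b$. The gates $\pi$ and $\ex$ deliver the point $\zeta+z$. So a wire acts as the identity on the data.

The construction uses a bounded number of routines, each with at most $N^8$ letters. It also uses a bounded number of short pieces with prescribed addresses, namely the branching below and the tests of Section~\ref{s.7}. We place the pieces in disjoint layers of values of $\xi_k/h$. Each routine gets its own pair of hyperplanes $\xi_k={\rm const}$, in which the counter snakes out and back. There is room for this, since a hyperplane contains at least $(c_0N)^9$ addresses. Consecutive parts are joined by disjoint paths with a bounded number of steps. Paths merge only where their continuations agree.

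\subsection{Programs}
For each of the six spaces $Y\ne X_q$, fix an ordinary address $\alpha_Y$ of size $O(h)$ and the chart $\psi_Y\colon Y\to X$, $\psi_Y(z)=\alpha_Y+\delta z$. The chart of $X_q$ is $\psi_q$. To each gate $f\colon Y\to Y'$ we assign a \emph{program} $\sigma(f)$, which is a word in the gates. The \emph{renormalized gate} is
\[
f'=\psi_{Y'}^{-1}\circ\sigma(f)\circ\psi_Y .
\]
Thus the program of $f$ should turn the data $\delta z$ into $\delta f(z)$. Some programs contain a \emph{correction}. This is a routine, built in Section~\ref{s.7}, that acts as the identity on the data.

\smallskip
\emph{The slabs.} Multiply $y$ by $h/(\delta W)$ and apply $\xi_1\leftarrow\xi_1+y$. A point of the $m$th slab is now in the cell of an address shifted by $mhe_1$. From here on, each $m$ has its own routine. Count $mh(e_1+e_y)$ as part of the reference point, undo the two operations, and translate by $\delta mWe_y$. This restores the data $\delta z$.

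Now apply $g_m$ with its translations multiplied by $\delta$. If $g_m$ involves $E$, replace $E$ by the following: multiply $u_1$ by $h/\delta$, apply $E$ exactly $N$ times, and scale $u_1$ back. The data is now $\delta g_m(z)$. Finally, multiply it by $c_1h/\delta$, where $c_1$ is a small constant power of two, run a correction, and scale back.

\smallskip
\emph{The gate $\rho$.} The table is copied by extrapolation. Consider the matrices
\[
A_t=\delta\begin{pmatrix}1&0\\-\delta&1\end{pmatrix}\begin{pmatrix}1&t\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&\delta\end{pmatrix}
=\delta\begin{pmatrix}t&t\delta-1\\1-t\delta&2\delta-t\delta^2\end{pmatrix},
\]
acting on $(\xi,u)$. They depend affinely on $t$, and $A_{1/\delta}(\xi,u)=(\xi,\delta^2u)$. Let $\nabla$ be the forward difference, and define integers $c_i$ by
\begin{equation}\label{e.newton}
\sum_{i=0}^{N^2}c_i\phi(i)=\sum_{l=0}^{N^2}\binom{1/\delta}{l}\nabla^l\phi(0).
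\end{equation}
The right side is $\phi(1/\delta)$ for polynomials of degree at most $N^2$. Therefore
\[
p(x)=\sum_ic_i\,p(A_ix).
\]
The integers $|c_i|$ have binary digits in positions $0,\dots,\bar\jmath$, where $\bar\jmath=O(N^2\log N)$.

Commutators of a call with shears of $w$ of coefficient $\delta$, conjugated by quarter turns of $w$, give the map $w\leftarrow w\pm\delta p(u)$. The matrix $JA_i/\delta$ is a product of $O(N^2)$ shears and scalings that do not involve $w$. Conjugating by it, we can add $\pm\delta p(A_ix)$ to $w$ when the $x$-data is $\delta x$.

The program changes the sign of $w$ and halves $w$ exactly $\bar\jmath$ times. Then, for $j=\bar\jmath,\dots,0$, it adds ${\rm sign}(c_i)\delta p(A_ix)$ to $w$ for each $i$ such that the $j$th digit of $|c_i|$ is $1$, and it doubles $w$ unless $j=0$. The result is $\delta\rho(z)$. The program has $O(N^7\log N)$ letters.

\smallskip
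\emph{The peripheral gates.} Their programs are as follows.
\begin{itemize}
\item[$S$:] a correction, $y\leftarrow\lambda y$, and $y\leftarrow\theta y$.
\item[$\bar S$:] $y\leftarrow y/\theta$, $y\leftarrow y/\lambda$, and a correction.
\item[$B$:] a correction, and $B$ at the reference point $\alpha_1$.
\item[$\pi$:] a correction, $B$ at the reference point $\alpha_2$, and $\pi$ at the reference point $0$.
\item[$q$:] the gate $q$.
\item[$\ex$:] the gates $q$ and $\ex$, which bring the point to the cell of $\alpha_3$; then a correction, multiplication by $\delta/\lambda$, and translation by $\delta\alpha_3$.
\end{itemize}

Lastly, let $\Delta$ be the ball of radius $\delta$ about one more ordinary address $\alpha_0$. The word $\fw_0$ begins there, runs a wire, and maps $\alpha_0+z$ to $\psi_X(\alpha_0+z/2)$. Property (F0) is now clear.

\subsection{The table}
The programs ask $p$ to be close to a given affine function $p_\alpha$ on the cell of each address $\alpha$ in use. This function is constant, except at the \emph{dials} of Section~\ref{s.7}. At a dial, $p_\alpha(\xi)=c\,(\xi-\alpha)_1e_y$, with a \emph{setting} $c=O(N)$ to be chosen later.

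\begin{lemm}\label{l.table}
For any such settings there is a table $p$ such that $p-p_\alpha$ is negligible on the complex polydisc of radius $h/4$ about each $\alpha$. On the domain of $\rho$ it satisfies $p=O(1)$ and $Dp=O(N^2)$.
\end{lemm}

\begin{proof}
Convolve the indicator function of $[-h/2,h/2]$ with a Gaussian of standard deviation $h/\log N$. The result is a difference of two error functions. On the complex discs of radius $h/4$ about the points of $h\ZZ$, their arguments have modulus at least ${\rm const}\cdot\log N$ and lie within $30^\circ$ of the real axis. So on these discs the convolution differs negligibly from $1$ or $0$. It is bounded by $e^{\log^2N}$ on the strip $\lvert{\rm Im}\,\cdot\rvert\le h$. By Bernstein's approximation theorem, it differs negligibly from a polynomial $\chi_0$ of degree at most $N^{3/2}$ on any fixed bounded part of the strip of half-width $h/3$. Put $p(\xi)=\sum_\alpha p_\alpha(\xi)\prod_i\chi_0((\xi-\alpha)_i)$. At each real point only boundedly many terms are not negligible, which gives the bounds.
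\end{proof}

We call the machine \emph{ideal} if $p$ is any polynomial in $\xi$ of degree at most $N^2$ close enough to this table, $\gamma$ is close to $h$, $\Gamma$ is close to $I$, and $\theta$ is small. By inspection of the programs:
\begin{equation}\label{e.ideal}
\text{\emph{renormalization maps the ideal machine $(p,\gamma,\Gamma,\theta)$ to $(p,\gamma,\Gamma,\lambda\theta)$.}}
\end{equation}
Moreover, the programs are the true itineraries on slightly enlarged domains, and the orbits stay away from the boundaries of the boxes.

\section{Corrections}\label{s.7}

The \emph{error} of a perturbation $(\id+e)\circ f$ of $f$ is the vector field $e$. To first order, the error of $f\circ\tilde f$ is $e+f_*\tilde e$. A change of coordinates by a field $U$ produces the \emph{coboundary} $U-f_*U$. A \emph{table error} replaces $p(x)$ by $p(x)+\beta(x)$, where $\beta$ is an arbitrary function of $x$. In this section we compute to first order, and we treat $p$ as equal to $p_\alpha$ on each cell.

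Let $V$ be the space of polynomial vector fields of degree at most $a$. Let $\cE$ be the space of assignments of an error in $V$ to each core letter. The following assignments are \emph{trivial}.
\begin{itemize}
\item[(T1)] The errors $U-(t\circ g)_*U$ of $t\circ g$ and $U-\omega_{0*}U$ of $\omega$, where $U\in V$ has the form $(U_1(x),U_2(x)+U_3(x)w)$.
\item[(T2)] The variation of $\gamma$.
\item[(T3)] The error of $\omega$ produced by a table error of degree at most $a$.
\item[(T4)] The constant error $t/h$ of each letter $t\circ g$.
\end{itemize}
As $N\to\infty$, the steps and $E$ tend to the identity. Let $\cZ\subset\cE$ be the span of the limits of the trivial errors.

\subsection{Tests}
A \emph{relator} is one of the following words, or a conjugate of one by a word in the affine generators.
\begin{itemize}
\item[(R1)] A word in the affine generators whose product is the identity.
\item[(R2)] The commutator of $E$ with one of these maps: a unit translation in a coordinate other than $u_1$ and $y$; the scaling $y\leftarrow2y$; a shear $u_l\leftarrow u_l+z_i$ with $l\in\{2,3\}$ and $z_i\ne y$. Also the word expressing that the scaling $u_1\leftarrow2u_1$ conjugates $E^2$ to $E$.
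\item[(R3)] The word expressing that $w\mapsto2w$ conjugates $K$ to $K^2$. Its three calls use one cell, on which $p_\alpha$ is $0$, $e_y$, or $e_v$.
\end{itemize}
A \emph{test} consists of a call, a relator, and an inverse call. The two outer calls use a cell reserved for this test, its \emph{dial}.

Such a word revisits points, so we insert steps. Let $(z^j)$ be the orbit of $0$ under the word. We apply the $j$th map at the reference point $z^j+ho^j$, with an \emph{offset} $o^j\in\ZZ^d$ independent of $N$, and join these points by steps. We impose three conditions.
\begin{itemize}
\item At each $E$, the $u_1$- and $y$-offsets vanish.
\item The two outer calls have the same $x$-offset, and so do the three calls in (R3).
\item The ordinary addresses have distinct offsets, with $\xi_k$-component above any given level. The cells used by $\omega$ have offsets with $\xi_k$-component below any given negative level.
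\end{itemize}
These conditions can be met. Put the calls that share an $x$-offset at distinct $y$-offsets, put all the remaining addresses far apart, and join them by disjoint lattice paths. For an affine generator the offset may be any distant even point of an open cone, and the accompanying step is arbitrary. We use finitely many tests, chosen before $W$. We then take $W$ large enough to contain them, and $c_0$ smaller than half of the distances between distinct $\xi$-parts of the points $z^j$.

By the first two conditions, a test acts as the identity on the data. This remains true for every $\gamma$, every table error, and every common length of the unit translations.

Errors displace the reference point between the two uses of the dial. The \emph{value} $\phi(e)$ of the test at $e\in\cE$ is the limit, as $N\to\infty$, of the $u_1$-component of this displacement.

\begin{lemm}\label{l.tests}
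If all tests above some level have value zero at $e\in\cE$, then $e\in\cZ$.
\end{lemm}

\begin{proof}
Conjugation by affine words lets us read every component of a field at every dyadic point. So we may treat values as vector fields.

\emph{Steps.} Two multisets of steps with the same sum can be completed, by the same additional steps, to self-avoiding paths. Comparing the two resulting tests shows that the error of the step $t$ is $\ell(t/h)$ for a linear map $\ell\colon\RR^d\to V$. A letter $t\circ g$ applied at the offset $o$ then contributes, together with the adjacent paths,
\[
g_*\ell(o)+e_{t\circ g}-\ell(Dg\,o+t/h).
\]
This must be independent of $t$ and, for affine $g$, of $o$. Hence $g_*\ell(o)=\ell(Dg\,o)$. Translations show that $\ell(o)$ is a constant field, and $G$ shows that it is a fixed multiple of $o$. After subtracting a multiple of (T4), the steps have no error and $e_{t\circ g}=e_g$ does not depend on $t$. Comparison with the empty relator now shows that every relator has error zero.

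\emph{Affine generators.} By (R1), $g\mapsto e_g$ extends to a cocycle on $\ZZ[\frac12]^d\rtimes G$. The map $Z=2I$ acts on homogeneous fields of degree $j$ by the factor $2^{1-j}$. Subtracting a coboundary, we make $e_Z$ linear. For $g\in G$ we have $(1-Z_*)e_g=(1-g_*)e_Z$. The left side has no linear part and the right side is linear. So $e_g$ is linear, and $e_Z(z)=cz$ for some scalar $c$.

For the translation $t$ by a dyadic vector $\zeta$, the relation $Zt=t^2Z$ gives $(Z_*-1-t_*)e_t=-2c\zeta$. The terms of highest degree show that $e_t$ is constant, and then $c=0$. As $e_t$ is additive in $\zeta$, the coboundary of a linear field removes it. Then $e_g$ is linear and invariant under translations, hence zero. So on the affine generators $e$ is the coboundary of some $U\in V$. We subtract this coboundary from all errors.

\emph{The map $E$.} By (R2), $e_E$ depends only on $(u_1,y)$. The shears show that it is parallel to $\partial_y$, and the scaling of $y$ gives $e_E=\beta(u_1)y\partial_y$. The last relation gives $\beta(2u_1)=2\beta(u_1)$. So $\beta$ is linear, which is (T2).

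\emph{Calls.} In (R3) the call $K$ is the translation by $-p_\alpha$. Its remaining error is $e_K=e_K^0+(K_*-1)J_*U$, where $e_K^0$ is the error for $p_\alpha=0$. The relation says that the image of $e_K$ under $w\mapsto2w$ is $e_K+K_*e_K$. The terms of highest degree in $w$ show that $e_K$ has the form $\beta(x)\partial_w$. For $p_\alpha=0$ this is (T3). For $p_\alpha=e_y$ and $e_v$ it shows that $U$ has the form required in (T1).
\end{proof}

\subsection{Producing a prescribed error}

\begin{lemm}\label{l.span}
The $a$-jets at $0$ of the fields $g^*\partial_y$ span $V$, where $g$ ranges over the group generated by $G$ and $E^N\colon y\leftarrow e^{u_1}y$.
\end{lemm}

\begin{proof}
The span is invariant under $G$, hence under ${\rm GL}_d(\RR)$, and so it is graded. It contains the constant fields. Pulling back $\partial_{u_1}$ by $u_1\leftarrow e^{u_2}u_1$, and then by $E^N$, gives $e^{-u_2}\partial_{u_1}$ and $e^{-u_2}(\partial_{u_1}-y\partial_y)$. So the span contains $u_2^j\partial_{u_1}$ and $u_2^{j-1}y\partial_y$ for $1\le j\le a$. In degree $j$, the divergence free fields form an irreducible module, and so does the quotient by them. The two fields therefore generate all fields of degree $j$.
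\end{proof}

\begin{lemm}\label{l.correct}
Let $\cE'$ be a space of errors, independent of $N$, that is separated by the tests above every level. Given an integer $c>0$, there is a correction with $O(N^2)$ letters and the following property. For every linear map $\mathcal K\colon\cE'\to V$ of norm at most $N^c$, its dials can be set to values $O(N)$ so that the $a$-jet at $0$ of its error is $\mathcal K(e)$ for all $e\in\cE'$. On a fixed complex ball of data, the correction amplifies errors of letters by at most $N^{c+O(1)}$.
\end{lemm}

\begin{proof}
Choose maps $g_l$ such that the jets of $g_l^*\partial_y$ form a basis of $V$. For each $l$, choose tests one above the other whose values $\phi_{il}$ form a basis of the dual of $\cE'$. Let $c_{il}$ be their settings and put $\varepsilon=N^{-c-4}$. For each $l$ in turn, the correction applies $g_l$, multiplies the data by $\varepsilon$, runs the tests, and undoes the first two maps. The multiplication is done by halving the coordinates cyclically.

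Suppose the reference point is displaced by $\zeta$ between the two uses of a dial with setting $c_{il}$. The inverse call then adds $c_{il}\zeta_{u_1}e_y$. Undoing the multiplication by $\varepsilon$ multiplies terms of degree $j$ by $\varepsilon^{j-1}$. So, for settings of size $O(N)$, the $a$-jet of the error of the correction is
\[
\varepsilon^{-1}\Big(\sum_{i,l}c_{il}\,(\phi_{il}+o(1))\otimes g_l^*\partial_y+\mathcal R\Big)+O(N^3).
\]
Here $\mathcal R$ and the terms $o(1)$ do not depend on the settings. We have $\mathcal R=O(N)$, because $O(N)$ letters are executed at each dyadic scale. The tensors $\phi_{il}\otimes g_l^*\partial_y$ form a basis of ${\rm Hom}(\cE',V)$. Hence the required equation is a fixed point problem for a continuous map of a ball of radius $O(N)$ into itself, and Brouwer's theorem solves it. The same count gives the last assertion.
\end{proof}

The list of letters in a correction does not depend on the settings. So we may first fix all programs, then the settings, and then the table.

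\section{Stability of the core}\label{s.8}

The programs of the core gates use only core gates. Let $L$ be the linearization of renormalization on their errors. Let $\cT$ be the finite-dimensional invariant space spanned by the variations of $(p,\gamma)$ among ideal machines and by the coboundaries of affine fields, one field on each space.

\begin{prop}\label{p.linear}
The corrections of the slabs can be chosen so that ${\rm dist}(L^ne,\cT)=O(\kappa^n)$ as $n\to\infty$, for every polynomial error $e$ and in every $C^r$ norm.
\end{prop}

\begin{proof}
We follow three kinds of errors: coboundaries, table errors, and errors of the slab gates alone. Every polynomial error is a sum of these. Write $\|\cdot\|_\varrho$ for the supremum norm on the complex polydisc of radius $\varrho$.

\smallskip
\emph{Step 1: coboundaries.} The operator $L$ maps the coboundary of $(U_Y)$ to that of $(\psi_Y^*U_X)$. Modulo affine fields this contracts $\|\cdot\|_\varrho$ by a factor $O(\delta)$.

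\smallskip
\emph{Step 2: table errors.} By \eqref{e.fetch} and the definition of tests, a table error $\beta$ does not affect the programs of the slabs. The program of $\rho$ turns it into a table error $\Psi\beta$. This is a finite combination of the functions $\beta(A_ix+(0,\alpha))$, where $\alpha$ runs over values of the counter. So $\Psi$ is compact for $\|\cdot\|_\varrho$, does not raise the degree of polynomials, and contracts derivatives of high order as strongly as we like. Its nonzero eigenvalues are therefore those of its diagonal blocks $\beta\mapsto\sum c_i\,\beta\circ A_i$ on homogeneous polynomials of degree $j$.

For $j\le N^2$ the block is $\beta\mapsto\beta(\xi,\delta^2u)$. Its eigenvalue $1$ corresponds to the variations of $p$, which $\Psi$ fixes. Its other eigenvalues are at most $\delta^2$.

For $j>N^2$ put $n=N^2+1$. We have $\|A_t\|\le n\delta$ for $0\le t\le N^2$, and $\|dA_t/dt\|=\delta(1+\delta)$. By \eqref{e.newton}, the norm of the block on symmetric multilinear forms is at most
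\[
\sum_{l<n}\binom jl(1+\delta)^l(n\delta)^{j-l}\le2\sum_{i\ge1}(n^2\delta)^i=O(N^{-12}),
\]
since $\binom jl\le(l+1)^{j-l}$. So $\Psi$ has spectral radius less than $\kappa$ modulo the variations of $p$.

\smallskip
\emph{Step 3: the effect of errors of letters.} Suppose the letters have holomorphic errors of size at most $1$ on the complex polydisc of radius $W/10$. We claim that the renormalized error is the sum of a table error, a coboundary, and a slab error. Up to a negligible term on the complex slabs $\{|x|,|v|<2W,\ |y-mW|<W/7\}$, this slab error is holomorphic and bounded by $N^{O(1)}$ on a polydisc of radius ${\rm const}\cdot N$.

In the programs of the slabs we replace $p$ by $p_\alpha$, at a negligible cost. The data is at scale $O(h)$ or smaller, and the partial compositions and their inverses have derivatives $N^{O(1)}$. This gives the claim for these programs.

Cut the program of $\rho$ at the moment when $w$ has been halved $\bar\jmath$ times. Before this moment, and up to a bounded affine map, the current point is $(\alpha+Ax,Cw)$, where $(x,w)$ is the input of the gate. Here
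\[
\|A\|,\|C\|=O(N^2\delta),\qquad\|A^{-1}\|\le N^{O(1)},\qquad\|C\|\,\|C^{-1}\|\le N^{O(1)},
\]
although $\|C^{-1}\|$ is huge. An error $(e^x,e^w)$ made at this point pulls back to $(A^{-1}e^x,C^{-1}e^w)$. The value of the second component at $w=0$ is a table error. By the mean value theorem, the rest is bounded by $N^{O(1)}$ on the polydisc of radius $N$.

After the cut, we express the current point through the \emph{output} $(x,w)$ of the gate. It has the same form, with a negligible function of $x$ added to $Cw$. Indeed, the remaining calls evaluate $p$ only on the cell of $0$, and the scale of $w$ never again drops by more than a factor $N^{O(1)}$. So the same argument applies.

Thus the error of $\rho'$ is a table error plus $U_{\rm b}-\rho_*U$, with fields $U$ and $U_{\rm b}$ bounded by $N^{O(1)}$. Subtracting the coboundary of $(U,U_{\rm b})$ moves these fields to the slabs. This proves the claim. For errors of letters that are given only on the cells, the same estimates bound the resulting slab error on the complex slabs.

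We now fix the corrections. Let $\cE'\subset\cE$ be a graded complement of the space of leading homogeneous parts of elements of $\cZ$. Then $\cE=\cZ\oplus\cE'$, and the tests separate $\cE'$ by Lemma~\ref{l.tests}. Take the slab error just obtained, leave out the contribution of the correction, and express it at the scale $c_1h$. It is bounded by $N^{O(1)}$ on a fixed ball, and it does not depend on the settings. By Lemma~\ref{l.correct}, the correction can cancel its $a$-jet for all $e\in\cE'$. The Schwarz lemma then shows that, for $e\in\cE'$ and up to the negligible term, the new slab error satisfies
\begin{equation}\label{e.small}
\|\cdot\|_\varrho\le N^{O(1)}(\varrho/N)^{a}\|e\|.
\end{equation}

\smallskip
\emph{Step 4: slab errors.} Let $\|s\|_*$ be the infimum of $\|s^1\|_\varrho+N^a\sup|s^2|$ over the decompositions $s=s^1+s^2$, with the supremum taken on the complex slabs. Suppose $\|s\|_*\le1$. By \eqref{e.fetch} and Lemma~\ref{l.table}, the errors of the letters are $e+O(N^{-a})$ on the cells. Here $e$ does not depend on the cell and is bounded on a polydisc of radius ${\rm const}\cdot\varrho$.

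Choose $U$ in (T1) and the table error in (T3) homogeneous. This gives a basis of $\cZ$ with linearly independent leading parts. After rescaling $z$ by $\varrho$ and normalizing, the trivial errors converge to these leading parts as $N\to\infty$, because $\varrho\to\infty$ and $\gamma\varrho^2\to0$. Hence
\[
e=e_{\rm triv}+e'+e''
\]
with uniformly bounded terms, where $e_{\rm triv}$ is a combination of trivial errors, $e'\in\cE'$, and $e''$ has zero $a$-jet. On the polydisc of radius $W$ we have $e''=O(\varrho^{-a})$.

Trivial errors produce no slab error. Indeed, the special form of $U$ makes (T1) the effect of a true coboundary plus a table error. The cases (T2) and (T3) are covered by \eqref{e.ideal} and Step~2. Finally, (T4) is a combination of (T1) for $U(z)=z$, of (T2), and of a variation of the length of the unit translations. The last of these affects no program.

By Step~3 and \eqref{e.small}, $Ls$ is the sum of a table error, a coboundary, a variation of $\gamma$, and a slab error of $*$-norm at most $N^{O(1)-a/3}$. The first three are bounded by constants depending on $N$. We choose $a$ so large that the last bound is less than $\kappa/2$. Iterating, and using Steps~1 and~2, proves the proposition.
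\end{proof}

From now on $N$ is fixed when we speak of $C^r$ norms, and the constants in such estimates may depend on $N$ and $r$.

\begin{lemm}\label{l.nonlinear}
For large $r$ there is a norm $\|\cdot\|$, equivalent to the $C^r$ norm, with the following property. Suppose the core gates differ from those of an ideal machine by a small error $e$. Then, after changing $(p,\gamma)$ and the affine charts by $O(\|e\|)$, the renormalized core gates have error at most $4\kappa\|e\|$.
\end{lemm}

\begin{proof}
Every partial composition in a program, starting with the chart, has derivative of norm at most $1/4$. Differentiate the renormalized gate $j\in\{r-1,r\}$ times. The only terms that contain $D^je$ carry $j$ factors of such a derivative. So for large $r$, both the new error $e'$ and its linearization satisfy
\begin{equation}\label{e.LY}
\|D^je'\|_{C^0}\le\tfrac\kappa2\|D^je\|_{C^0}+C\|e\|_{C^{j-1}} .
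\end{equation}
By \eqref{e.LY} and the compactness of $C^{r-1}\subset C^{r-2}$, the essential spectral radius of $L$ on $C^{r-1}$ is at most $\kappa/2$ \cite{Hen}. A spectral value on $C^{r-1}/\cT$ of modulus greater than $\kappa$ would have an eigenfunctional. By Proposition~\ref{p.linear}, this functional would vanish on the dense set of polynomial errors. So there is no such value, and some equivalent norm $|\cdot|$ on $C^{r-1}$ satisfies ${\rm dist}(Le,\cT)\le2\kappa|e|$.

By Taylor's formula, $|e'-Le|=o(\|e\|_{C^r})$ as $e$ tends to $0$ and the parameters tend to their initial values. Absorbing an element of $\cT$ into the parameters and the charts gives $|e'|\le2\kappa|e|+o(\|e\|_{C^r})$, and preserves \eqref{e.LY}. The norm $\|e\|=|e|+c\|D^re\|_{C^0}$ has the required property for small $c>0$.
\end{proof}

\section{Aiming at the saddle}\label{s.9}

It remains to correct the peripheral gates. In the first two subsections we assume that all gates other than those under discussion are ideal.

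\subsection{The gates $S$ and $\bar S$}
Write the perturbed gates as $S\circ(\id+e_S)$ and $(\id+e_{\bar S})\circ\bar S$. As relators we use $g^{-1}\bar SgS$ and their conjugates, where $g$ is the identity, the scaling of any coordinate, or a unit translation in a coordinate other than $y$. We insert no steps in the $y$-direction between $S$ and $\bar S$.

If all tests vanish, then $e_{\bar S}=-e_S$ and $e_S$ is invariant under all these $g$. So $e_S$ is a multiple of $y\partial_y$, which is the variation of $\theta$. On a complement of this line in $V^2$, Lemma~\ref{l.correct} lets us cancel the $a$-jets of the renormalized errors. As in \eqref{e.small}, the linearized renormalization then contracts $\|\cdot\|_\varrho$ by $N^{O(1)-a/3}$ modulo this line. The number $\theta$ cancels from all these formulas. So Lemma~\ref{l.nonlinear} holds for this pair, uniformly in $\theta$. The new value of $\theta$ is $\lambda\theta(1+O(\|e\|))$.

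\subsection{The gates $B$, $\pi$, $q$, and $\ex$}
Let $e_B$, $e_\pi$, and $e_q$ be the errors of the first three gates. Write the error of $\ex$ as $e_0/\theta+Y$, where $e_0$ is a constant and $Y(\alpha_3)=0$. We measure errors by the norm of $e=(e_B,e_\pi,e_q,e_0,Y)$, and we linearize at $\Gamma=I$.

The error of a wire is $\sm_0/\theta+\sm_1+O(\theta)$, where
\[
\sm_0=e_0+e_\pi(b),\qquad\sm_1(z)=Y(z)+De_\pi(b)(z-\alpha_3).
\]
As a relator we take a wire to $\zeta_1$, followed by the conjugate of a wire to $\zeta_2$ by the sign change of the data. The large term cancels, and the displacement is $\sm_1(\zeta_1)-\sm_1(\zeta_2)+O(\theta)$. We may also conjugate the second wire by a shear $z_i\leftarrow z_i+\theta z_j$, which is available through $S$ and $\bar S$. This adds $(\sm_0)_j$ to the $i$th component of the displacement.

So the errors of these relators have limits as $\theta\to0$. The limits depend only on $(\sm_0,\sm_1)$, and the corresponding tests separate these pairs. We pass to this limit. By Lemma~\ref{l.correct}, for errors of degree at most $a$, the corrections can add to $e_B'$, $e_\pi'$, and $Y'$ any $a$-jets that depend linearly on $(\sm_0,\sm_1)$ with norm $N^{O(1)}$. The only constraint is $Y'(\alpha_3)=0$.

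Put $Z_0U(z)=\delta^{-1}U(\delta z)$, and $Z_iU(z)=\delta^{-1}U(\alpha_i+\delta z)$ for $i=1,2$. Without corrections, the programs give
\begin{gather*}
e_B'=Z_1e_B,\qquad e_\pi'=Z_0e_\pi+Z_2e_B,\qquad e_q'=Z_0e_q,\qquad e_0'=e_0+e_q(b),\\
Y'(z)=De_q(b)(z-\alpha_3)+\lambda^{-1}Y(\alpha_3+\lambda(z-\alpha_3)).
\end{gather*}
The nonlinear part of $Y$ is that of $\sm_1$. So we can cancel the terms of degrees $2,\dots,a$ in $Y'$, and we do so. The nonaffine parts of $e_B$, $e_\pi$, and $e_q$ decay like $n\delta^n$ by themselves.

Now suppose that $e$ is affine. Define
\begin{gather*}
\sm(z)=\sm_0+D\sm_1(\alpha_3)(z-b),\\
\sn=e_q+(Z_0-1)e_\pi+Z_2e_B,\qquad\so=Z_2(Z_1-1)e_B .
\end{gather*}
The fields $\sm$ and $\sn$ are affine, and $\so$ is constant. Substitution gives
\begin{equation}\label{e.chain}
\sm'=\sm+\sn,\qquad\sn'=Z_0\sn+\so,\qquad\so'=\so/\delta .
\end{equation}
All three vanish on the space $\cT'$ spanned by the variations of $\Gamma$ and the affine changes of coordinates in $X_q$.

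Affine additions to $(e_B,e_\pi,Y)$ can change $(\sm,\sn,\so)$ arbitrarily. Indeed, the linear part of $\sn$ determines $De_B$, and then $\so$ determines $e_B(0)$. Next, $\sn(0)$ determines $e_\pi(0)$, and $\sm(b)$ determines $De_\pi\,b$; here we use $b\neq0$. Finally, $D\sm$ determines $Y$. In particular the map $e\mapsto(\sm,\sn,\so)$ is onto, and a count of dimensions shows that its kernel is $\cT'$.

For the linear parts and for the constant parts, the system \eqref{e.chain} has the matrices
\[
\begin{pmatrix}1&1\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&1&0\\0&\delta^{-1}&1\\0&0&\delta^{-1}\end{pmatrix}.
\]
The tests observe $\sm$, so the corrections can replace the first columns by any columns we like. Since the entries above the diagonal equal $1$, we can make both matrices nilpotent. All coefficients used here are bounded by $N^{O(1)}$. We apply the same feedback, as a function of $\sm$, to all errors.

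Let $L$ be the resulting linearized renormalization, and let $L_a$ be its truncation to $a$-jets. We have shown that $\|L_a^n\|_\varrho\le N^{O(1)}n\delta^n$ modulo $\cT'$. As in Section~\ref{s.8}, $\|L\|_\varrho\le N^{O(1)}$ and $\|L-L_a\|_\varrho\le N^{O(1)-a/3}$. Since $\delta=N^{-5}\kappa$, there is $n$ independent of $a$ with $\|L_a^n\|_\varrho\le\kappa^n/2$ modulo $\cT'$. For $a$ large, $\|L^n\|_\varrho\le\kappa^n$ modulo $\cT'$.

The proof of Lemma~\ref{l.nonlinear} now applies, with the domains of $q$ and $\ex$ rescaled to $\mathbf C$. There are two additional terms. Passing from the limit back to a small $\theta$ costs $O(\theta\|e\|)$. The error of a single wire is $O(\|e\|/\theta)$, so the quadratic remainder is $O(\|e\|^2/\theta^2)$.

\subsection{Proof of Proposition~\ref{p.machine}}
Now perturb all gates at once. Let $\eta_1$, $\eta_2$, and $\eta_3$ be the norms of the errors of the core, of $(S,\bar S)$, and of $(B,\pi,q,\ex)$. The programs of each family use no gate of a later family. No coordinate of the data is ever compressed by more than one factor $\theta$. Hence errors of earlier families, and the changes of charts and parameters that they cause, enter a later family multiplied by $O(1/\theta)$. So one renormalization gives
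\[
\eta_1'\le4\kappa\eta_1,\qquad\eta_2'\le4\kappa\eta_2+C\frac{\eta_1}\theta,\qquad
\eta_3'\le5\kappa\eta_3+C\frac{\eta_1+\eta_2}\theta+C\frac{\eta_3^2}{\theta^2},
\]
where $C$ does not depend on $\theta$. Moreover, $\theta'/\theta\in[\lambda/2,2\lambda]$. Since $\kappa=N^{-3}\lambda^4$, for small $\epsilon>0$ the conditions
\[
\eta_1\le\epsilon^3\theta^4,\qquad\eta_2\le\epsilon^2\theta^3,\qquad\eta_3\le\epsilon\,\theta^2
\]
are preserved. The successive changes of $(p,\gamma,\Gamma)$ have sum $O(\epsilon)$, so the estimates apply at every level. These conditions at level zero define $\cV$.

Every machine in $\cV$ is thus infinitely renormalizable, and at every level its gates and wires are as close to ideal ones as we wish. In particular, at every level the word $\fw_0$ maps $\Delta$ into the copy of $\Delta$ at the next level. At level zero, the word $\fw_0$ of level $n$ reads $\sigma^n(\fw_0)$. So the points of $\Delta$ have itinerary $\fw$. After the initial word $\fw_0$, their orbits consist of programs, which stay away from the boundaries of the boxes. This is (F1).

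Finally, a block of level $n$ is a gate of level $n$, written in a composition of $n$ affine charts. These charts have determinants close to $\delta^d$, and at level $n$ the parameter $\theta$ is at least $(\lambda/2)^n$ times its initial value. So the logarithm of the Jacobian of the block is $O(n+1)$. This is (F2), and the proof is complete. \qed

\end{document}
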